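\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\title[First stabilization of hypersurfaces]{Complex cobordism \\ and the first stabilization of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Sym}{\mathrm{Sym}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
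\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{nt}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\begin{abstract}
Let $X$ be a smooth complex hypersurface of degree $d\geq3$ and dimension $n\geq3$ without non-zero primitive Hodge classes, for instance any $X$ of odd dimension or a very general $X$ of even dimension. We prove that $X\times\PP^1$ is irrational. This applies to cubics of every dimension $n\geq 3$. For $d\geq4$, we also prove that $X$ is not birational to a conic bundle. The obstruction comes from the quantum period of $X$, computed with a formal group law of large height.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
Katzarkov--Kontsevich--Pantev--Yu \cite{KKPY} used Iritani's blow-up formula \cite{Iritani} to show that a very general cubic fourfold is irrational. Gu\'er\'e \cite{Guere} made their atoms compatible with integral Hodge structures in dimension four. These arguments compare an $n$-fold with all possible blow-up centers, hence with all varieties of dimension at most $n-2$. They have reached some fivefolds \cite{CKK} and the product of a cubic threefold with $\PP^1$ \cite{GX}, but the centers become harder to control as $n$ grows.

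Degeneration methods have no such restriction on the dimension. By Hotchkiss \cite{Hotchkiss} and B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ}, a very general hypersurface of degree at least four is not stably rational. The same holds for a very general cubic threefold \cite{EGFS}. These theorems do not apply to a prescribed smooth hypersurface, nor to cubics of dimension at least four. Our main result addresses both cases, after one stabilization.

\begin{thm*}[see Theorem \ref{main}]
Let $X\subset\PP^{n+1}$ be a smooth complex hypersurface of degree $d\geq3$ and dimension $n\geq3$. Assume that $n$ is odd, or that $n$ is even and $H^n(X,\QQ)_{\mathrm{prim}}$ has no non-zero Hodge class. Then $X\times\PP^1$ is not birational to $Y\times\PP^2$ for any variety $Y$. In particular, $X\times\PP^1$ is irrational.
\end{thm*}

By the Noether--Lefschetz theorem, the assumption holds for very general $X$. Some assumption is needed, since there are rational smooth cubics in every even dimension. Moreover, $\PP^1$ cannot be replaced by an arbitrary projective space: Tschinkel--Zhang \cite{TZ} construct stably rational smooth cubics in every dimension $n\geq3$.

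Cubics are birational to conic bundles. Koll\'ar \cite{Kollar} and Fiammengo \cite{Fiammengo} exclude this for very general hypersurfaces of large degree, the latter for $d\geq3\lceil(n+2)/4\rceil$, and \cite{Fiammengo} asks about all $d\geq4$. The same proof answers this question.

\begin{thm*}[see Theorem \ref{conic}]
If $X$ is as above and $d\geq4$, then $X$ is not birational to a conic bundle.
\end{thm*}

Here is the idea. The quantum period of $X$ is governed by the numbers $(de)!/(e!)^{n+2}$. Choose a prime $p<d$ not dividing $d$, and replace each factor $i$ by the $i$-series, in a variable $z$, of a formal group law of large height over $\FF_p$. One factor of the numerator is more divisible by $p$ than all factors of the denominator, so the fraction has no pole at $z=0$. In this sense $X$ behaves like a variety without rational curves. By contrast, the lines through a point of $\PP^m$ produce a pole of order $m+1$.

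We compare the two behaviours without factoring the birational map. Lines on one side become curves with prescribed contacts with the base locus on the other side. We regard these contacts as a cobordism class on a space of jets, and deform this class to one coming from the ambient projective space (Proposition \ref{transport}). Such a class cannot raise the order of the difference equation of the period (Theorem \ref{order}).

Several ingredients come from earlier work. The hypergeometric series and the localization at the two poles of $\PP^1$ are Givental's \cite{Givental}. Factorization is due to Beilinson--Drinfeld \cite{BD}, and its use to bound poles follows Kontsevich--Soibelman \cite[Section 6]{KS}. Lemma \ref{tower} is a form of the decomposition of the $E_2$-monoid $\mathbb N$ into even cells, compare \cite{Rotation}. Lemma \ref{smooth} is a variant of a lemma of Denef--Loeser \cite{DL}. We were also guided by the birational invariance of symplectic uniruledness \cite{HLR}, by curve counts in Morava $K$-theory \cite{AMS}, and by the torsion orders of generic hypersurfaces \cite{CL}. No theorem of Gromov--Witten theory is used in the proofs.

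\section{Factorizable classes}
We work over $\CC$. Stacks are algebraic and of finite type. They carry an action of the \emph{rotation group} $\CC^*$, which scales the coordinate $t$ of $\Af^1\subset\PP^1$. Morphisms, bundles and ideals are equivariant. The cohomology of a stack means that of the homotopy type of its quotient by $\CC^*$.

\subsection{Complex cobordism}
Fix a prime $p$. Let $M$ be periodic complex cobordism localized at $p$, with its $E_\infty$-structure as a Thom spectrum. Its odd coefficients vanish, and its ring $\LL$ of even coefficients is the Lazard ring over $\ZZ_{(p)}$, a domain. The equivariant cohomology of a point is $\LL[[z]]$, where $z$ is the first Chern class of $T_0\Af^1$.

\begin{nt}
If $u_1,u_2,\dotsc$ are first Chern classes of line bundles and $a_i\in\ZZ$, then $[a_1u_1+a_2u_2+\dotsb]$ is the first Chern class of the corresponding tensor product. We put $[a]!=[z][2z]\dotsm[az]$. The monic equation of an effective divisor $D\subset\Af^1$ is denoted by $\delta_D$.
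\end{nt}

For a smooth stack $\cY$ and a closed subset $\cS$, let $\mathbf M_\cS(\cY)$ be the infinite loop space of $M$-cochains supported on $\cS$. Its group of components is $M^0_\cS(\cY)$. We use three operations on cochains:
\begin{itemize}
\item[(a)] pull-back;
\item[(b)] product with the Thom class of a section of a vector bundle, which cuts the support down to the zero locus;
\item[(c)] push-forward along a proper representable morphism of smooth stacks.
\end{itemize}
They commute with external products and \'etale base change up to coherent homotopy. For (a), this is the functoriality of cochains. For (b), it is the defining property of the Thom spectrum: the symmetric monoidal functor $W\mapsto M\wedge S^W$ on complex vector spaces is trivialized. Operation (c) is the trace $g_*g^!M\to M$ of the six-functor formalism \cite{Volpe,HM}, composed with this trivialization for the relative tangent complex. On cohomology groups, we also use the Thom isomorphism and the excess intersection and localization formulae.

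\subsection{Factorization}
Fix an integer $r\geq1$, and let $C$ be $\Af^1$ or $\PP^1$. Let $\Delta\subset\Sym^NC$ be the locus of divisors supported at one point.

A \emph{factorizable stack} is a family $\cY_N\to\Sym^NC$, for $1\leq N\leq r$, together with isomorphisms between $\cY_a\times\cY_b$ and the pull-back of $\cY_{a+b}$ over the locus of pairs of disjoint divisors. These isomorphisms are required to be associative and commutative. Factorizable closed subsets, morphisms, bundles and sections are defined in the same way.

Consider the following coloured operad $\cP$. A colour of degree $N$ is a connected $\CC^*$-variety $S$ with an \'etale map $S\to\Sym^NC$; it carries a divisor $D_S\subset S\times C$. An operation with inputs $(S_i)_{i\in I}$, where $I\neq\emptyset$, and with output $S$ is a family of maps $S\to S_i$ such that the pull-backs of the $D_{S_i}$ are disjoint and add up to $D_S$. Let $\cP_{\leq N}$ be the full suboperad on the colours of degree at most $N$.

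Let $\cY$ be a smooth factorizable stack and $\cS$ a factorizable closed subset. Products of pull-backs make $S\mapsto\mathbf M_{\cS_S}(\cY_S)$ a $\cP_{\leq r}$-algebra in spaces.

\begin{dfn}
A \emph{factorizable class of order $N$} on $(\cY,\cS)$ is a morphism of $\cP_{\leq N}$-algebras from the terminal algebra to this algebra. If no order is mentioned, it is $r$.
\end{dfn}

Thus a factorizable class $c$ consists of cochains $c_N$ which coherently restrict to $c_a\times c_b$ on pairs of disjoint divisors. Operations (a), (b) and (c), applied to factorizable data, are morphisms of algebras. Hence they preserve factorizable classes and homotopies between them.

\begin{lem}\label{tower}
A factorizable class of order $N-1$ determines a cochain on $\cY_N$ over the complement of $\Delta$. The space of its extensions to order $N$ is the space of extensions of this cochain to $\cY_N$.

Consequently, if $G^*_N$ denotes the cohomology of $\cY_N$ with supports in $\cS_N|_\Delta$, then an extension exists when $G^1_N=0$. If an extension exists, the homotopy classes of extensions form a torsor under $G^0_N$, compatibly with (a), (b) and (c).
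\end{lem}

\begin{proof}
In $\cP_{\leq N}$, a colour of degree $N$ is an input only of unary operations, whose outputs again have degree $N$. So a $\cP_{\leq N}$-algebra amounts to a $\cP_{\leq N-1}$-algebra, a presheaf on the colours of degree $N$, and a map to this presheaf from the operadic left Kan extension \cite[Section 3.1.3]{HA}. For the terminal algebra, the value of this Kan extension at $S$ is the nerve of the category of operations with output $S$ and at least two inputs.

This category is empty if $D_S$ is connected. Otherwise we claim that it is contractible. Let $o$ be the object given by the connected components of $D_S$, with symmetric powers of $C$ as inputs. Given any object $x=(S_i)$, each $S_i$ accounts for some of these components, say of degrees $N_j$. Pull $S_i$ back to the disjoint locus of $\prod_j\Sym^{N_j}C$, and let $S_i'$ be the connected component receiving $S$. This defines a functor $x\mapsto x'=(S'_i)$ with a natural morphism $x\to x'$. There is also a morphism $o\to x'$. It is unique, because a splitting of a divisor over a connected base is determined by one fibre. These two natural transformations contract the nerve.

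The Kan extension is therefore the sieve of those $S$ for which $D_S$ is disconnected. This is an \'etale covering sieve of $\Sym^NC\setminus\Delta$, so the first assertion follows from \'etale descent for cochains. The others follow from the fibre sequence of cochains with supports.
\end{proof}

\subsection{Jets and their series}
Let $X=\{F=0\}\subset\PP^{n+1}$ be smooth of degree $d$ prime to $p$, with $n\geq3$. Let $k\in\{0,1\}$ and put
$$V=X\times\PP^k\subset P=\PP^{n+1}\times\PP^k.$$
Let $H=(H_1,H_2)$ be the hyperplane classes. An element of $M^0(V)[[z]]$ is \emph{ambient} if it is a polynomial in $H_1,H_2$ over $\LL[[z]]$. Here $M^0(V)$ is the non-equivariant group.

By the Lefschetz theorem, $H^*(V,\ZZ_{(p)})$ is free and the polynomials in $H$ form a direct summand. Hence the quotient of $M^0(V)[[z]]$ by the ambient classes is a finite free $\LL[[z]]$-module. As $H$ is nilpotent, we obtain:
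\begin{equation}\label{saturated}
\text{if $i\neq0$ and $[a_1H_1+a_2H_2+iz]\cdot\alpha$ is ambient, then $\alpha$ is ambient.}
\end{equation}

\begin{dfn}
Fix $K>dr$. The stack $\cJ_N$ parametrizes a divisor $D\in\Sym^N\Af^1$, line bundles $L_1,L_2$ on the finite scheme $KD$, and sections
$$f=(f_1,f_2)\in H^0(L_1)^{n+2}\times H^0(L_2)^{k+1}$$
such that each vector $f_i$ vanishes to order at most $r$ at each point of $D$. The closed subset $\cS_N$ is defined by $F(f_1)=0$ on $KD$.
\end{dfn}

The stack $\cJ$ is smooth and $(\cJ,\cS)$ is factorizable. Trivializing the $L_i$ gives the \emph{polynomial chart}, a smooth atlas of $\cJ_N$. It is open in the affine space of pairs $(f,D)$, where $f$ is a vector of polynomials of degree less than $KN$.

Put $\Lambda=\{0,\dotsc,r\}^2$. For $e\in\Lambda$, consider the map
$$\iota_e\colon P\to\cJ_N,\qquad \xi\mapsto(t^e\xi,N\cdot0),$$
where $t^e\xi=(t^{e_1}\xi_1,t^{e_2}\xi_2)$. Along $\iota_e$, the coefficient of $t^i$ in $f_a$ takes values in copies of a line bundle with Chern class $[H_a+(e_a-i)z]$. The preimage of $\cS_N$ is $V$, since $K>dr$. So pull-back and the Thom isomorphism send $c_N\in M^0_{\cS_N}(\cJ_N)$ to a class
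$$c_{e,N}\in M^0(V)[[z]].$$

\begin{dfn}
Invert the $[iz]$ for $i\neq0$, and put
$$I_e=\frac{\prod_{i=1}^{de_1}[dH_1+iz]}{\prod_{i=1}^{e_1}[H_1+iz]^{n+2}\prod_{i=1}^{e_2}[H_2+iz]^{k+1}},\qquad
\varepsilon_{e,N}=\prod_{\substack{0\leq i<KN\\ i\neq de_1}}[dH_1+(de_1-i)z].$$
Let $I=\sum_{e\in\Lambda}q^eI_e$. The \emph{series} of a factorizable class $c$ on $(\cJ,\cS)$ is
$$J(c)=\sum_{e\in\Lambda}q^eI_e\Bigl(1+\sum_{N=1}^r y^N\frac{c_{e,N}}{[N]!\,\varepsilon_{e,N}}\Bigr).$$
\end{dfn}

All series are taken modulo $q_1^{r+1}$, $q_2^{r+1}$ and $y^{r+1}$. For $\beta=(e,N)$, we write $Q^\beta=q^ey^N$.

\section{Reduction to ambient classes}

\subsection{Classes from the ambient space}
Let $\cA_N$ parametrize a family $(D_j)_{j\in\Lambda}$ of effective divisors on $\PP^1$, with sum $D$ of degree $N$, and line bundles $L_1',L_2'$ on $KD$. This is a smooth factorizable stack over $\PP^1$. Its components are indexed by the degrees $\nu=(\nu_j)$ of the $D_j$. We put
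$$B_a=\sum_{j\in\Lambda}j_aD_j,\qquad b=(\deg B_1,\deg B_2).$$

Let $\cB_N$ be the union over $\nu$ of the closed substacks of $\cJ_N\times_{\Sym^N\Af^1}\prod_j\Sym^{\nu_j}\Af^1$ on which each $f_a$ vanishes along $B_a$. It is smooth and finite over $\cJ_N$. It maps smoothly to $\cA_N$ by $L'_a=L_a(-B_a)$. On $\cB_N$, the section $f_a$ comes from a section $f_a'$ of $L_a'$ on $KD-B_a$. The restriction of $F(f'_1)$ to $KD-dB_1$ is a section $\sigma$ of a vector bundle, and its zero locus is the preimage of $\cS_N$. All these data are factorizable.

Let $\rho$ be a factorizable class on $\cA$, with no support condition. We pull it back to $\cB$, multiply by the Thom class of $\sigma$ and push forward. The result is a factorizable class $\Psi(\rho)$ on $(\cJ,\cS)$.

Let $\rho_\nu(x_1,x_2,z)\in\LL[[x_1,x_2,z]]$ be the restriction of $\rho$ to the locus $D_j=\nu_j\cdot0$, where $x_a=c_1(L'_a|_0)$. Put $\rho_0=1$ and
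$$R=\sum_\nu q^by^N\frac{\rho_\nu(x_1,x_2,z)}{\prod_j[\nu_j]!}.$$
We view $R$ as an operator. The variable $x_a$ acts first, multiplying the coefficient of $q^ey^N$ by $[H_a+e_az]$.

\begin{lem}\label{formula}
The classes $\Psi(\rho)_{e,N}$ are ambient, and $J(\Psi(\rho))=R\,I$.
\end{lem}

\begin{proof}
Fix $\nu$, and factor $\cB_N\to\cJ_N$ as the closed embedding followed by the projection. The map $\iota_e$ extends to $P\times\Sym^N\Af^1$ by letting $D$ vary, and the preimage of $\cS_N$ is then $V\times\Sym^N\Af^1$. By base change and localization, the projection contributes the factor $[N]!/\prod_j[\nu_j]!$, which lies in $\LL[[z]]$.

The image of $\iota_e$ misses the closed substack unless $e\geq b$, in which case it is contained in it. Then $\rho$ restricts to $\rho_\nu([H+(e-b)z],z)$. The normal bundle of the embedding and the Thom class of $\sigma$ contribute respectively
$$\prod_{0\leq i<b_1}[H_1+(e_1-i)z]^{n+2}\prod_{0\leq i<b_2}[H_2+(e_2-i)z]^{k+1}
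\quad\text{and}\quad\frac{\varepsilon_{e,N}}{\prod_{0\leq i<db_1}[dH_1+(de_1-i)z]}.$$
All these factors are ambient, and the product of the last two is $\varepsilon_{e,N}I_{e-b}/I_e$.
\end{proof}

\begin{pro}\label{transport}
Let $c$ be a factorizable class on $(\cJ,\cS)$ such that all $c_{e,N}$ are ambient. Then $c$ is homotopic to $\Psi(\rho)$ for some $\rho$. In particular, $J(c)=R\,I$.
\end{pro}

\begin{proof}
Suppose that $\rho$ and the homotopy are constructed to order $N-1$. In each component of $\cA_N$, the reduced preimage of $\Delta$ is smooth and homotopy equivalent to $\PP^1\times B(\CC^*)^2$. It has no odd cohomology, so $\rho$ extends to order $N$ by Lemma \ref{tower}. By the same lemma, the extensions $c$ and $\Psi(\rho)$ differ by a class $\gamma$ supported on $\cS_N|_\Delta$. We must change the extension of $\rho$ so that $\gamma=0$.

Stratify $\cS_N|_\Delta$ by the order of vanishing $j\in\Lambda$ of $f$ at the point $t_0$ of $D$. On the stratum $\cS^j$ we have $f=(t-t_0)^jf'$, and the equation is $F(f_1')=0$ modulo $(t-t_0)^{KN-dj_1}$. Since $X$ is smooth, this equation is transverse. Thus $\cS^j$ is smooth, and $\iota_j\colon V\to\cS^j$ is a homotopy equivalence.

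Suppose that $\gamma$ comes from a class supported on the closed union of the strata indexed by an upper subset of $\Lambda$. Let $j$ be minimal in this subset, and let $\gamma_j\in M^0(V)[[z]]$ be the class induced on $\cS^j$. By the excess intersection formula, $c_{j,N}-\Psi(\rho)_{j,N}$ is the product of $\gamma_j$ with
$$\prod_{i=2}^N[iz]\ \prod_{i=1}^{j_1}[H_1+iz]^{n+2}\prod_{i=1}^{j_2}[H_2+iz]^{k+1}\prod_{0<i<KN-dj_1}[dH_1-iz].$$
Hence $\gamma_j$ is ambient, by Lemma \ref{formula} and \eqref{saturated}. Write $\gamma_j=g(H_1,H_2,z)$.

Take the component of $\cA_N$ in which one point of $D$ is assigned to $D_j$ and the others to $D_{(0,0)}$. Add to $\rho_N$ the push-forward of $g(x_1,x_2,z)$ from the preimage of $\Delta$, where $x_a$ is the Chern class of $L'_a$ at the point of $D$. This changes $\Psi(\rho)_N$ by a class supported on the strata $\cS^{j'}$ with $j'\geq j$. By transversality of the equation, that class induces $\gamma_j$ on $\cS^j$. So the new difference comes from a class supported on the remaining strata. After finitely many steps, $\gamma=0$.
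\end{proof}

\subsection{Difference operators}
Choose $h$ with $p^h\geq(n+2)r$. From now on, we reduce the coefficients of all series by the homomorphism $\LL\to\FF_p$ classifying the Honda formal group law of height $h$. For $i\neq0$, the series $[iz]\in\FF_p[[z]]$ then vanishes to order exactly $p^{hv_p(i)}$.

Let $\cD=\FF_p[[x_1,x_2,x_3,z]][q_1,q_2,y]$, truncated as before. Besides the commutative product, it has the composition product
$$(Q^\alpha g)\circ(Q^\beta g')=Q^{\alpha+\beta}\,g([x+\beta z],z)\,g'(x,z).$$
This is the composition of operators if $x_3$ multiplies the coefficient of $q^ey^N$ by $[Nz]$. We have $R\in\cD[1/z]$ and $R\equiv1$ modulo $y$.

\begin{lem}\label{normalize}
We have $\cD\circ R=R\circ\cD$.
\end{lem}

\begin{proof}
Write $R=\sum_\beta Q^\beta R_\beta(x,z)$, and let $R^\infty$ be the series defined in the same way at $\infty\in\PP^1$. Let $\lambda\in\ZZ^3$ and let $g$ be a power series. We claim that, for the commutative product,
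\begin{equation}\label{double}
\Bigl(\sum_\beta Q^\beta\,g(x,z,[\beta z])\,R_\beta([x+\lambda z],z)\Bigr)\cdot R^\infty\in\cD.
\end{equation}
Take line bundles $L'_a$ on $\PP^1\times B(\CC^*)^2$ with Chern class $[x_a+\lambda_az]$ at $0$ and $x_a$ at $\infty$. They let us pull $\rho$ back to $\prod_j\Sym^{\nu_j}\PP^1\times B(\CC^*)^2$. Multiply it by a lift of $g$, evaluated at the Chern classes of the fibres at $0$ of $\cO(B_1)$, $\cO(B_2)$ and $\cO(D)$. The integral over this product of projective spaces is a power series in $x$ and $z$. A fixed point consists of a part at $0$ and a part at $\infty$, and $\rho$ factorizes there. Summing over $\nu$, the localization formula gives \eqref{double}.

For $g=1$ and $\lambda=0$, we see that $R\cdot R^\infty$ is a unit of $\cD$. So the sum in \eqref{double} always belongs to $R\cdot\cD$. By the formula for $\circ$, both $\Theta\circ R$ and $R\circ\Theta$ then have the form $R\cdot\Theta'$, for every $\Theta\in\cD$. In both cases the additive map $\Theta\mapsto\Theta'$ commutes with multiplication by $y$ and is the identity modulo $y$. As $y$ is nilpotent, it is bijective. Hence $\cD\circ R=R\cdot\cD=R\circ\cD$.
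\end{proof}

Let $\eta\in X$ and $\Gamma=\{\eta\}\times\PP^k$. Restriction to $\Gamma$ sets $H_1=0$. Let $\cD_0=\FF_p[[z]][q_1,q_2,y]\subset\cD$.

\begin{thm}\label{order}
Assume $p<d$. Let $c$ be as in Proposition \ref{transport}, and let $J=J(c)|_\Gamma$. Then
$$\cD J=\sum_{j=0}^k\cD_0\,x_2^jJ.$$
\end{thm}

\begin{proof}
We first prove this for $I|_\Gamma=u\,I'$, where
$$u=\sum_aq_1^a\frac{[da]!}{([a]!)^{n+2}},\qquad I'=\sum_a\frac{q_2^a}{\prod_{i=1}^a[H_2+iz]^{k+1}}.$$
Let $1\leq a\leq r$, with $p^v\leq a<p^{v+1}$. The denominator $([a]!)^{n+2}$ has order at most $(n+2)rp^{hv}\leq p^{h(v+1)}$. Since $p^{v+1}\leq da$, the numerator has the factor $[p^{v+1}z]$, of order $p^{h(v+1)}$. So $u$ is a unit of $\cD_0$, and it commutes with $x_2$. Furthermore, $x_1I'=x_3I'=0$ and $x_2^{k+1}I'=q_2I'$. The assertion for $I|_\Gamma$ follows by induction on the order in $q_2$.

Now $J=R\,I|_\Gamma$. Let $\Theta\in\cD$. By Lemma \ref{normalize}, we can move $\Theta$ across $R$, apply the assertion for $I|_\Gamma$, and move the result back. Moving an operator across $R$ does not change it modulo $y$. So
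$$\Theta J=\sum_{j=0}^ka_jx_2^jJ+y\,\Theta'J\qquad\text{with }a_j\in\cD_0,\ \Theta'\in\cD.$$
We conclude by iteration.
\end{proof}

\section{Birational geometry of hypersurfaces}
We now assume that $X$ has no non-zero primitive Hodge class.

\subsection{The class of a birational map}
Let $Y$ be a projective variety. Embed $Y\times\PP^2$ by the product of $\cO(1)$ with the cube of a very ample bundle on $Y$. We treat two cases together:
\begin{itemize}
\item[(P)] $k=1$, $\ell=1$ and $Z=Y\times\PP^2$;
\item[(C)] $k=0$, $\ell=2$ and $Z\subset Y\times\PP^2$ is a variety whose general fibre over $Y$ is a smooth conic.
\end{itemize}
A \emph{small curve} is a line in a general fibre in case (P), and a general fibre in case (C). These are the only curves of degree at most $\ell$ through a general point of $Z$. If $u\colon\PP^1\to Z$ parametrizes one, then
\begin{equation}\label{small}
\deg u^*T_Z=h^0(u^*T_Z(-1))=k+2.
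\end{equation}

Suppose that there is a birational map $\Phi\colon V\dashrightarrow Z$, with inverse $\pi$. It is given by a vector $s$ of bihomogeneous forms whose zero locus in $V$ has codimension at least two. We multiply $s$ by the square of a linear form on $\PP^{n+1}$ and, in case (C), by the square of the coordinate of $\PP^0$. The bidegree $m=(m_1,m_2)$ of $s$ then satisfies $m_1,m_2\geq\ell$. Since $k\leq1$, the zero locus of $s$ does not dominate $X$.

Choose a smooth open set $U\subset Z$, whose complement meets a general fibre in codimension at least two, on which $\pi$ is a morphism. On $U$, the vector $\pi^*s$ vanishes along a divisor $E=\sum v_iE_i$. We may assume that the $E_i$ are smooth and disjoint. As $\pi$ is an open immersion outside $E$, its Jacobian divisor has the form $\sum a_iE_i$.

Let $\zeta\in U\setminus E$ be general and put $\xi=\pi(\zeta)$. We take for $\Gamma$ the fibre of $V\to X$ through $\xi$, so that \emph{$s$ has no zero on $\Gamma$}. We fix homogeneous coordinates for $\xi$, and take $s(\xi)$ as coordinates for $\zeta$.

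A general small curve through $\zeta$ lies in $U$ and is transverse to the $E_i$. Let $e^*$ be the bidegree of its image in $V$, and let $N^*$ be its intersection number with $E$. Then $m\cdot e^*-N^*=\ell$. Moreover $e_1^*>0$, and $N^*>0$ because of the linear factor of $s$. We choose $r\geq e_1^*,e_2^*,N^*$. We then choose $K>dr$ such that $K\geq2\max(a_i,v_i)+2$ for all $i$, and such that $Z$ is defined by equations of degree less than $K-1$.

\begin{dfn}
Let $\cC_N^\circ\subset\cS_N$ be the set of $(f,D)$ with the following property. At each point $t_0$ of $D$, there is an $i$ such that $t_0$ has multiplicity $v_i$ and $f$ represents, without base point, a jet $\pi\circ\alpha$. Here $\alpha$ is a jet in $U$ meeting $E_i$ transversally at $t_0$. Let $\cC_N$ be the reduced closure of $\cC^\circ_N$.
\end{dfn}

The family $\cC$ is factorizable and invariant under translations. In the polynomial chart, $\delta_D$ divides $s(f)$ on $\cC_N$. The quotient
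$$w=s(f)/\delta_D$$
depends continuously on $(f,D)$. On $\cC_N^\circ$, it represents $\alpha$ modulo $(t-t_0)^{(K-1)v_i}$.

\begin{lem}\label{smooth}
The stack $\cC_N$ is smooth along $\cC^\circ_N$, of codimension $KN+N+\sum a_i$ in $\cJ_N$, where the sum runs over the points of $D$. Its tangent vectors there come from deformations of the pairs $(t_0,\alpha)$.
\end{lem}

\begin{proof}
By factorization we may assume $D=v_it_0$. Consider the map $(t_0,\alpha)\mapsto(t_0,\pi\circ\alpha)$ on jets of length $Kv_i$ meeting $E_i$ transversally at $t_0$. The Jacobian of $\pi$ has order $a_i$ along $\alpha$, so the differential of this map has a kernel of constant dimension $a_i$. A neighbourhood of $(t_0,\alpha)$ is therefore mapped submersively onto a submanifold of codimension $a_i+1$. The equation of $X$ adds $KN$ to the codimension, and the shape of $D$ adds $v_i-1$.

It remains to show that any sequence in $\cC^\circ_N$ converging to $(f,D)$ eventually lies in this submanifold. By continuity of $w$, the base points of the corresponding jets in $U$ converge to $\alpha(t_0)$, so they lie on $E_i$. Hence each divisor of the sequence has a single point, which we translate to $t_0=0$. The jets $\alpha_\mu$ of the sequence converge to $\alpha$ modulo $t^{Kv_i-\kappa}$, where $\kappa=\max(a_i,v_i)$.

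In local coordinates, write $\alpha_\mu=\alpha'_\mu+\theta_\mu$, where $\alpha'_\mu\to\alpha$ and $t^{Kv_i-\kappa}$ divides $\theta_\mu$. As $Kv_i\geq2\kappa$, we have
$$\pi\circ\alpha_\mu=\pi\circ\alpha'_\mu+d\pi_{\alpha'_\mu}(\theta_\mu),$$
and the last term tends to zero. On multiples of $t^{Kv_i-\kappa}$, the linear maps $d\pi_{\alpha'_\mu}$ and their limit all have kernels of dimension $a_i$. So we can replace $\theta_\mu$ by a sequence tending to zero without changing $\pi\circ\alpha_\mu$.
\end{proof}

\begin{lem}\label{class}
There is a factorizable class $c$ on $(\cJ,\cC)$ which is the fundamental class of $\cC_N$ near its smooth points. All $c_{e,N}$ are ambient.
\end{lem}

\begin{proof}
We construct ideals $\mathfrak a_N$ on $\cC_N$, trivial on the smooth locus and with smooth blow-ups, such that $\mathfrak a_{a+b}$ is the product of $\mathfrak a_a$ and $\mathfrak a_b$ over disjoint divisors.

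By induction and \'etale descent, the last condition defines $\mathfrak a_N$ over the complement of $\Delta$. There the blow-up is locally a product of smooth blow-ups. Extend the ideal by schematic closure and blow it up. A reduced stack of finite type over $\CC$ has a desingularization by blow-ups centered over its singular locus \cite{Temkin}; apply this to the result. The composite is the blow-up of a single ideal, which is trivial on the smooth locus of $\cC_N$ and is a power of $\mathfrak a_N$ over the complement of $\Delta$. Raising the previous ideals to the same power completes the induction.

The blow-ups form a smooth factorizable stack, proper and representable over $\cJ$. Let $c$ be the push-forward of the class $1$.

By the Riemann--Roch theorem, the Chern--Dold character of $c_{e,N}$ is a combination of classes of algebraic cycles on $V$, with coefficients in $(\LL\otimes\QQ)[[z]]$. By our assumption on $X$, these cycle classes are polynomials in $H$. Since the quotient by the ambient classes is torsion-free, $c_{e,N}$ is ambient.
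\end{proof}

\subsection{The first pole}
Define the \emph{weight} of $q^ey^N$ to be $m\cdot e-N$.

\begin{lem}\label{constant}
Let $\xi'\in\Gamma$ and assume $(t^e\xi',N\cdot0)\in\cC_N$. Then $m\cdot e-N\geq0$. If $\xi'=\xi$, then $m\cdot e-N\geq\ell$.
\end{lem}

\begin{proof}
The first assertion holds because $t^N$ divides $t^{m\cdot e}s(\xi')$ and $s(\xi')\neq0$.

For the second, take a sequence $(f_\mu,D_\mu)$ in $\cC^\circ_N$ converging to $(t^e\xi,N\cdot0)$, and points $t_\mu\in D_\mu$. Then $w_\mu\to t^{m\cdot e-N}\zeta$, and $w_\mu(t_\mu)$ is a non-zero vector of the cone over $E$. As $\zeta$ is not in the closure of $E$, we get $m\cdot e-N\neq0$.

Assume $m\cdot e-N=1$, and let $\epsilon_\mu$ be the norm of $w_\mu(t_\mu)$. A subsequence of $w_\mu(t_\mu+\epsilon_\mu\tau)/\epsilon_\mu$ converges to $a+\tau\zeta$, where $a$ is a unit vector over the closure of $E$. This is a line through $\zeta$. The equations of $Z$ vanish on it to order at least $K-1$ at $\tau=0$, so it lies in $Z$. Hence $\ell=1$.
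\end{proof}

\begin{cor}\label{weights}
The series $J(c)|_\Gamma$ has no term of negative weight. The series $\varphi=J(c)|_\xi$ is equal to $1$ plus terms of weight at least $\ell$.
\end{cor}

\begin{proof}
For $N>0$, use Lemma \ref{constant} and the support of $c_N$. For $N=0$, use $m_1,m_2\geq\ell$.
\end{proof}

\begin{pro}\label{pole}
The coefficient of $q^{e^*}y^{N^*}$ in $\varphi$ has a pole of order exactly $k+2$ at $z=0$.
\end{pro}

\begin{proof}
Write $(e,N)=(e^*,N^*)$. We work in the polynomial chart, with the lift of the rotation action that fixes $o=(t^e\xi,N\cdot0)$. Let $A$ be the affine space of pairs $(f,D)$ with
$$f=t^e\xi+\text{terms of lower degree}.$$
It is a representation with origin $o$ and positive weights. Its Euler class is
$$\mathrm{eu}(A)=([e_1]!)^{n+2}([e_2]!)^{k+1}[N]!.$$

\emph{Step 1: the coefficient as an integral.}
Divide $F(f_1)$ by $\delta_D^K$, and let $\psi(f,D)$ consist of the coefficients of $t^i$ in the remainder, for $de_1\leq i<KN$. The map $\psi$ vanishes on $A$ and on $\cC_N$. It is a submersion along $A$. Indeed, some $\partial_aF(f_1)$ is a non-zero polynomial of degree $(d-1)e_1$, so its multiples and the polynomials of degree less than $de_1$ span $\CC[t]$.

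Near $A$, the locus $\Sigma=\{\psi=0\}$ is therefore smooth, and $c_N$ is the push-forward of a class $c'$ on $\Sigma$ supported on $\cC_N$. Restricting to the points $(t^e\xi',N\cdot0)$ near $o$, we get
$$c_{e,N}|_\xi=c'|_o\prod_{de_1<i<KN}[(de_1-i)z].$$
Hence the coefficient in question is $c'|_o/\mathrm{eu}(A)$.

\emph{Step 2: the support.}
Let $(f,D)\in A\cap\cC_N$. Then $F(f_1)=0$ identically, since $KN>de_1$. So $w$ is a polynomial of degree $\ell$, with leading coefficient $\zeta$ and with values in the cone over $Z$. If the map to $Z$ that it defines is not constant, it parametrizes a small curve.

If this map is constant, so is the map defined by $f$, because $\Phi$ is a local isomorphism at $\xi$. Then $f_a=\delta_{B_a}\xi_a$ for some divisors $B_a$, and $w$ vanishes on the divisor $m_1B_1+m_2B_2-D$, of degree $\ell$. Each point of $B_1+B_2+D$ has multiplicity at least $\ell$ in that divisor. For points of $D$ this is Lemma \ref{constant}, and for the others it follows from $m_a\geq\ell$. So there is only one such point.

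Thus in case (P) we have $w=t\zeta+\bar w$, with $\bar w$ in the cone over the plane through $\zeta$. In case (C) we have
$$w=(t-b)^2\zeta+(t-b)a\,\zeta_1+a^2\zeta_2\qquad(a,b\in\CC)$$
for a fixed parametrization of the conic, and we put $\bar w=-2b\zeta+a\zeta_1$. In both cases $\bar w$ is the coefficient of $t^{\ell-1}$ in $w$, it determines $w$, and it lies in a fixed space $\CC^{k+2}$ of weight one. Moreover, $\bar w=0$ only at $o$. As the weights of $A$ are positive, $\bar w$ is proper on $A\cap\cC_N$.

Euclidean division and a linear projection extend $\bar w$ to an equivariant morphism $A\to\CC^{k+2}$. The push-forward of $c'|_A$ is an element $g(z)\in\LL[[z]]$, and localization gives
$$\frac{c'|_o}{\mathrm{eu}(A)}=\frac{g(z)}{z^{k+2}}.$$

\emph{Step 3: we have $g(0)=1$.}
A general value of $\bar w$ corresponds to a parametrization $u$ of a general small curve with $u(\infty)=\zeta$. Any $f$ above it represents $\pi\circ u$, which has bidegree $e$. So $f$ has no base point, and $D=u^*E$. The fibre of $A\cap\cC_N$ over this value is thus a single point, which lies in $\cC^\circ_N$. Near this point, $c'$ is the fundamental class of $\cC_N$ in $\Sigma$.

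By Lemma \ref{smooth} and \eqref{small}, the expected dimension of the intersection of $A$ and $\cC_N$ in $\Sigma$ is
$$(n+2-d)e_1+(k+1)e_2-\sum a_i=\deg u^*T_Z=k+2.$$
Let $(\dot f,\dot D)$ be tangent to both $A$ and $\cC_N$. Then $dF(\dot f_1)$ is divisible by $\delta_D^K$, hence zero. So $\dot f$ defines a section of $(\pi\circ u)^*T_V$ vanishing at $\infty$, and this section determines $\dot f$. By Lemma \ref{smooth}, it lies in the subsheaf $u^*T_Z(-\infty)$.

If this section is zero, then the deformation of each jet $\alpha$ is killed by $d\pi$, so it vanishes at $t_0$. Since $u$ is transverse to $E_i$, the point $t_0$ does not move, and $\dot D=0$. By \eqref{small}, the common tangent space has dimension at most $k+2$.

The intersection is therefore transverse, and $\bar w$ maps it bijectively, hence isomorphically, to a neighbourhood of the chosen value. Forgetting the rotation action and restricting to this neighbourhood gives $g(0)=1$.
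\end{proof}

\subsection{Irrationality}

\begin{pro}\label{impossible}
Assume that there is a prime $p<d$ dividing neither $d$ nor $\ell$. Then $V$ is not birational to $Z$.
\end{pro}

\begin{proof}
Otherwise, let $c$ be given by Lemma \ref{class} and put $J=J(c)|_\Gamma$. The operator
$$\Theta=[m_1x_1+m_2x_2-x_3]\in\cD$$
multiplies terms of weight $i$ by $[m_2H_2+iz]$. By Theorem \ref{order}, there are $b_j\in\cD_0$ with
\begin{equation}\label{equation}
\Theta^{k+1}J=\sum_{j=0}^kb_j\,x_2^jJ.
\end{equation}
By Corollary \ref{weights} and the relation $H_2^{k+1}=0$, all terms on the left have positive weight.

Consider the matrix of the vectors $x_2^jJ$ in the basis $(H_2^j)_{0\leq j\leq k}$. Its entries have terms of non-negative weight only, and it is the identity modulo $(q_1,q_2,y)$. The same then holds for its inverse. Hence all terms of the $b_j$ have positive weight.

Now restrict \eqref{equation} to $\xi$, that is, set $H_2=0$. By Corollary \ref{weights}, the series $\varphi-1$ and $x_2\varphi$ have terms of weight at least $\ell$ only. The part of weight $\ell$ of the equation therefore says that $[\ell z]^{k+1}\varphi_\ell$ belongs to $\cD_0$, where $\varphi_\ell$ is the part of weight $\ell$ of $\varphi$.

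As $p$ does not divide $\ell$, the series $[\ell z]$ vanishes to order one. So the poles of $\varphi_\ell$ have order at most $k+1$. This contradicts Proposition \ref{pole}, since $q^{e^*}y^{N^*}$ has weight $\ell$.
\end{proof}

\begin{thm}\label{main}
Let $X$ be a smooth complex hypersurface of degree $d\geq3$ and dimension $n\geq3$ without non-zero primitive Hodge classes. Then $X\times\PP^1$ is not birational to $Y\times\PP^2$ for any variety $Y$.
\end{thm}

\begin{proof}
Apply Proposition \ref{impossible} in case (P), with $p$ a prime factor of $d-1$.
\end{proof}

\begin{cor}
Let $X$ be a smooth cubic of odd dimension $n\geq3$, or a very general cubic of even dimension $n\geq4$. Then $X\times\PP^1$ is irrational.
\end{cor}

\begin{thm}\label{conic}
Let $X$ be as in Theorem \ref{main}, with $d\geq4$. Then $X$ is not birational to a conic bundle.
\end{thm}

\begin{proof}
A conic bundle over $Y$ is birational to a variety $Z$ as in case (C), by the anticanonical embedding of its generic fibre. One of $d-1$ and $d-2$ is odd and at least $3$. Any prime factor $p$ of it is odd and does not divide $d$, so Proposition \ref{impossible} applies.
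\end{proof}

\begin{rem}
The bound $k\leq1$ was used to make $\Gamma$ avoid the base locus of $\Phi$. The proof gives no information on $X\times\PP^2$. In particular, it does not decide whether a very general cubic of dimension at least four is stably rational. The assumption on Hodge classes was used only in Lemma \ref{class}.
\end{rem}

\end{document}
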